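\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\RIP}{\mathsf{RIP}}
\DeclareMathOperator{\tr}{tr}

\title{The Average-Case Semidefinite Complexity of Certifying\\ the Restricted Isometry Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
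An $M\times N$ matrix with independent sub-gaussian entries has the $(s,\delta)$ restricted isometry property (RIP) for $s$ up to order $\delta^2M/\log N$, but the known method for certifying this takes time $N^{O(1+s^2\log N/(\delta^2M))}$. Ding, Kunisky, Wein, and Bandeira showed that, for gaussian entries and constant $\delta$, polynomials of degree $o(s^2/M)$ fail at a related testing problem. Under the low-degree conjecture, this determines the exponent up to logarithmic factors.

We prove an unconditional lower bound for the certification problem itself. It holds against every semidefinite relaxation of the set of sparse vectors and for every sub-gaussian entry distribution. When $N\ge M^{1+\epsilon}$ and $\delta\sqrt{M/\log N}\ll s\ll\delta^2M/\log N$, the smallest relaxation that certifies RIP for a random matrix has size $N^{\Theta(s^2\log N/(\delta^2M))}$, and the least sum-of-squares degree is $\Theta(s^2\log N/(\delta^2M))$. No logarithmic factors are hidden, and $\delta$ may be any constant in $(0,1)$ or may tend to zero. Up to logarithmic factors in the exponent, the bound holds for all $N\ge C\delta^2M\log^2N$. We also extend the low-degree lower bound to all sub-gaussian ensembles when $N\ge C\delta^2M$. The main step shows that pseudo-calibration is nearly positive semidefinite, using a trace inequality in place of graph matrix expansions.
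\end{abstract}

\section{Introduction}

\subsection{Restricted Isometry Property}

Compressed sensing recovers a sparse signal from a small number of linear measurements. The standard sufficient condition on the measurement matrix is due to Cand\`es and Tao~\cite{CT05}. Write $\Sigma_s$ for the set of unit vectors in $\RR^N$ with at most $s$ nonzero entries.

\begin{definition}
A matrix $A\in\RR^{M\times N}$ is $(s,\delta)$-$\RIP$ if $1-\delta\le\|Ax\|^2\le1+\delta$ for all $x\in\Sigma_s$. We call these two conditions the lower and upper RIP inequalities.
\end{definition}

\noindent
Random matrices are $(s,\delta)$-$\RIP$ with high probability for $s\le c\delta^2M/\log N$ \cite{FR13}. Explicit constructions fall well short of this. Bourgain et al.~\cite{BDFKK11} were the first to pass $s=\sqrt M$ by a power of $M$, and K\"ummerle and Mixon~\cite{KM26} recently reached $s=M^{2/3-o(1)}$. One would therefore like to draw a random matrix and \emph{certify} it, by a procedure that accepts most samples and never accepts a matrix that is not RIP.

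Deciding RIP is NP-hard in the worst case~\cite{BDMS13}. For a random matrix, bounding the entries of $A^\top A-I$ gives a certificate when $s\le c\delta\sqrt{M/\log N}$. For larger $s$, the \emph{lazy algorithm} of Koiran and Zouzias~\cite{KZ14} inspects all sets of $r=O(s^2\log N/(\delta^2M))$ columns and takes time $N^{O(r)}$. On the side of hardness, Wang, Berthet, and Plan~\cite{WBP16} ruled out polynomial time in a regime with $\delta=o(1)$, assuming that dense subgraphs are hard to detect. Ding, Kunisky, Wein, and Bandeira~\cite{DKWB21} treated constant $\delta$ and subexponential time. They proved that polynomials of degree $o(s^2/M)$ cannot distinguish a gaussian matrix from one with a planted sparse vector near its kernel. The low-degree conjecture then implies that certification takes time $N^{\tilde\Omega(s^2/M)}$. Their gaussian calculation was later adapted to problems in sparse regression~\cite{BDT24,KKMR24}.

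\subsection{Our Contributions}

The result of~\cite{DKWB21} leaves three things open. Its consequence for certification rests on a conjecture, several forms of which now have counterexamples~\cite{HW21,BHJK25,JV26}. It determines the exponent only up to logarithmic factors. Finally, as its authors point out, its proof is specific to gaussian entries.

We address these points for semidefinite programming (SDP) relaxations, a class that includes the lazy algorithm and every level of the sum-of-squares (SoS) hierarchy. For any sub-gaussian ensemble with $N\ge M^{1+\epsilon}$, throughout the range $C\delta\sqrt{M/\log N}\le s\le c\delta^2M/\log N$, we show that the least size of a relaxation that certifies RIP with probability $1/2$ is
\[
N^{\Theta\left(s^2\log N/(\delta^2M)\right)}.
\]
So in this class the lazy algorithm is optimal up to a constant factor in the exponent. In particular, relaxations of polynomial size improve on the sparsity reached by the entrywise bound by at most a constant factor. At $s=\sqrt M$ and constant $\delta$, where the theorem of~\cite{DKWB21} gives no information, size $N^{\Theta(\log N)}$ is already needed. The lower bound applies even if only the lower RIP inequality is to be certified. We also strengthen the theorem of~\cite{DKWB21} in its own model, by proving a low-degree bound up to degree $cs^2\log^2(N/(\delta^2M))/(\delta^2M)$ for every sub-gaussian ensemble.

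Our results have two limitations. They concern restricted models of computation, and do not bound the running time of arbitrary algorithms. They also leave out nearly square matrices: the SDP bound needs $N\ge C\delta^2M\log^2N$ and the low-degree bound needs $N\ge C\delta^2M$, whereas the gaussian result of~\cite{DKWB21} holds for all $N\ge M$.

\subsection{Semidefinite Relaxations and RIP Certification}\label{sec:model}

We use the factorization form of the extended formulation model~\cite{Yan91,LRS15}.

\begin{definition}[Semidefinite scheme]
A semidefinite scheme of size $R$ is a family $(P_x)_{x\in\Sigma_s}$ of positive semidefinite $R\times R$ matrices. It certifies the lower RIP inequality for $A$ if there is $Q\succeq0$ such that
\begin{equation}\label{eq:cert}
\|Ax\|^2-(1-\delta)=\tr(P_xQ)\qquad\text{for all }x\in\Sigma_s.
\end{equation}
It certifies RIP if $1+\delta-\|Ax\|^2$ also has such a representation.
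\end{definition}

\noindent
The scheme may depend on $M,N,s,\delta$ and on the distribution of $A$, but not on $A$ itself. The certificate $Q$ may be any function of $A$.

To see that this covers SDP relaxations, let $\mathcal S$ be an affine slice of the $R\times R$ semidefinite cone containing a point $X_x$ for each $x\in\Sigma_s$. For each $A$, let $f_A$ be an affine objective with $f_A(X_x)=\|Ax\|^2$. Suppose $\inf_{\mathcal S}f_A\ge1-\delta$. Duality, applied in the smallest face of the cone containing $\mathcal S$, gives $Q\succeq0$ and $a\ge0$ with $f_A(X)-(1-\delta)=\tr(XQ)+a$ on $\mathcal S$. Hence \eqref{eq:cert} holds for the scheme $P_x=X_x\oplus1$ of size $R+1$.

The usual SoS relaxation describes $\Sigma_s$ by the equations
\begin{equation}\label{eq:axioms}
w_i^2=w_i,\qquad w_ix_i=x_i,\qquad \sum_iw_i=s,\qquad\|x\|^2=1.
\end{equation}
A certificate of degree $2r\ge2$ writes the left side of \eqref{eq:cert}, modulo these equations, as a sum of squares of polynomials of degree at most $r$. This gives a scheme of size at most $(2N+1)^r$: choose a feasible $w$ for each $x$, and let $P_x$ be the outer product with itself of the vector of monomials of degree at most $r$ in $(x,w)$.

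\subsection{The Planted Model and Pseudo-Calibration}\label{sec:planted}

Fix $K\ge1$ and $\delta_0\in(0,1)$. Let $\xi$ have mean $0$ and variance $1$, with $\EE e^{t\xi}\le e^{K^2t^2/2}$ for all $t\in\RR$. Under the \emph{null model} $\QQ$, the entries of $A$ are independent copies of $\xi/\sqrt M$. We assume throughout that $N$ is sufficiently large and that
\begin{equation}\label{eq:standing}
M\le N,\qquad0<\delta\le\delta_0,\qquad2\le s\le\delta^2M/\log N.
\end{equation}
We first reduce to symmetric entries that take finitely many values.

\begin{definition}[Column lists]\label{def:lists}
Let $k=\lfloor s/2\rfloor$ and $n=\lfloor N/(2k)\rfloor$. Fix $kn$ disjoint pairs $(j,j')$ of column indices, labeled by $(t,i)\in[k]\times[n]$, and put $u_{t,i}=(e_j-e_{j'})/\sqrt2$. Obtain $Y_{t,i}\in\RR^M$ from $\sqrt MAu_{t,i}$ by clipping each entry to $[-N,N]$ and rounding it toward zero to a multiple of $e^{-2N}$. For $x=(i,\sigma)$ in $\sX=[n]^k\times\{\pm1\}^k$, set
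\[
Y_x=(\sigma_1Y_{1,i_1},\dots,\sigma_kY_{k,i_k}).
\]
We identify $x$ with the vector $k^{-1/2}\sum_t\sigma_tu_{t,i_t}\in\Sigma_s$.
\end{definition}

\noindent
Under $\QQ$, the $Y_{t,i}$ are i.i.d.\ with a symmetric law $\gamma$, whose support $\Omega\subset\RR^M$ has size at most $e^{3N^2}$. We view them as $k$ lists of length $n$, from each of which $x$ selects one signed element.

\begin{definition}[Planted model]\label{def:planted}
Let $\beta=2\delta/(1-\delta)$. For $b\in\Omega^k$ put $G(b)=\|b_1+\dots+b_k\|^2/(kM)$. Let $\pi$ be the probability density with respect to $\gamma^{\otimes k}$ that is proportional to $e^{-\beta MG}$. The planted model $\PP$ has likelihood ratio $L=d\PP/d\QQ=\EE_x\pi(Y_x)$, where $x$ is uniform on $\sX$.
\end{definition}

\noindent
Up to rounding, $G(Y_x)=\|Ax\|^2$. For gaussian entries, $\PP$ is thus essentially a negatively spiked Wishart model, as used in~\cite{BKW20,DKWB21}.

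\emph{Pseudo-calibration}~\cite{BHK19} truncates a planted density to low degree and uses the result as a signed measure on solutions. We truncate according to the number of columns on which a function depends, after removing a rare event from $\pi$. The following statement outlines the proof.

\begin{proposition}[Informal]\label{prop:outline}
There is a truncation $\mu$ of $\pi$ for which each of the following holds with high probability under $\QQ$.
\begin{itemize}
\item[(1)] The total mass $\EE_x\mu(Y_x)$ is at least $1/2$.
\item[(2)] For a fixed family $0\preceq P_x\preceq I$ whose dimension is not too large, $\EE_x\mu(Y_x)P_x$ is positive semidefinite up to an exponentially small error.
\item[(3)] $\EE_x\,\mu(Y_x)\big(\|Ax\|^2-(1-\delta)\big)\le-c\delta$.
\end{itemize}
\end{proposition}

\noindent
Assertion (1) is Lemma~\ref{lem:mass} and assertion (2) is Theorem~\ref{thm:lift}. Assertion (3) follows from (1) and the scalar case of Theorem~\ref{thm:lift}. After the scheme is rescaled, (2) and (3) contradict \eqref{eq:cert}.

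\paragraph{Organization.}
Section~\ref{sec:main} states the lower bounds and recalls the matching upper bound. Section~\ref{sec:lift} proves the lifting theorem behind assertion (2). Section~\ref{sec:lower} analyzes the planted model and completes the proofs.

\paragraph{Notation.}
The letters $c,C$ denote positive constants that depend only on $K$ and $\delta_0$ and may change from line to line. Logarithms are natural. On a product probability space $\Omega^k$, a function has \emph{coordinate degree} at most $d$ if it is a sum of functions that each depend on at most $d$ coordinates. For $g:\Omega^k\to\RR$ and $U\subseteq[k]$, we write $g_U=\EE[g(b)\mid b_U]$ for the marginal and $g^{=U}=\sum_{V\subseteq U}(-1)^{|U\setminus V|}g_V$ for the Efron--Stein component. These components are orthogonal and sum to $g$. Norms of functions are $L^2$ norms unless marked otherwise. We identify a quadratic form on a Euclidean space with the corresponding symmetric operator.

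\section{Main Results}\label{sec:main}

We work in the setting of Section~\ref{sec:planted}, including assumption \eqref{eq:standing}.

\begin{theorem}\label{thm:main}
Suppose that $\ell:=\log\big(N/(\delta^2M\log^2N)\big)\ge C$. Then every semidefinite scheme of size
\[
R\le N^{-3}\exp\left(c\,\frac{s^2}{\delta^2M}\cdot\frac{\ell^3}{\log N}\right)
\]
certifies the lower RIP inequality for $A\sim\QQ$ with probability at most $C/\log^2N$.
\end{theorem}

\noindent
The proof is in Section~\ref{sec:lower}. Its main ingredient is a general statement about random lists, which uses the following two properties.

\begin{definition}
A function $\mu:\Omega^k\to\RR$ is $B$-bounded if $\|\mu_V\|_\infty\le3^{|V|}B$ for every $V\subseteq[k]$. It is $(d,\eta)$-positive if $\EE\mu f^2\ge-\eta\,\EE f^2$ for every $f$ of coordinate degree at most $d$.
\end{definition}

\begin{theorem}[Lifting]\label{thm:lift}
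There is an absolute constant $C_0$ such that the following holds for large $N$. Let $\gamma$ be a symmetric law with support $\Omega\subset\RR^M$ of size at most $e^{3N^2}$, and let $(Y_{t,i})_{t\in[k],i\in[n]}$ be i.i.d.\ with law $\gamma$. Suppose that $2kn\le N$, that $d\in[k]$, and that
\[
\alpha:=\frac{C_0k\log N}{nd}\le1.
\]
Let $\mu:\Omega^k\to\RR$ be $B$-bounded and $(4d,0)$-positive, and fix matrices $0\preceq P_x\preceq I_R$ for $x\in\sX$. Then, with probability at least $1-N^{-10}$,
\[
\EE_x\,\mu(Y_x)P_x\succeq-RB\alpha^{d/2}I_R.
\]
\end{theorem}

\noindent
We prove this in Section~\ref{sec:lift}. The estimates on $\pi$ needed to apply it also control the low-degree likelihood ratio. Recall that $\|L^{\le D}\|$ is the maximum of $\EE_\PP f/(\EE_\QQ f^2)^{1/2}$ over polynomials $f$ of degree at most $D$ in the entries of $A$.

\begin{theorem}\label{thm:ldlr}
Suppose that $s\ge C$ and $N\ge C\delta^2M$. Under $\PP$, the lower RIP inequality fails with probability $1-o(1)$. Moreover,
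\[
\|L^{\le D}\|^2\le1+C\sqrt{\frac{\delta^2M}{N}}\qquad\text{whenever}\qquad D\le c\,\frac{s^2}{\delta^2M}\log^2\frac{N}{\delta^2M}.
\]
\end{theorem}

\begin{remark}[Relation to extension complexity]
The idea of testing a semidefinite factorization against a pseudo-density is due to Lee, Raghavendra, and Steurer~\cite{LRS15}. Brown-Cohen and Raghavendra~\cite{BR19} used pseudo-calibration to prove average-case lower bounds for linear programs. Very recent preprints give exponential SDP lower bounds for the matching polytope~\cite{OAI26} and for constraint satisfaction problems~\cite{KL26}. We do not use these two works and have not compared their proofs with ours, so we claim no priority for exponential lifting as such. Our application needs three features of Theorem~\ref{thm:lift}: the alphabet may be exponentially large, the lists need only have length of order $(k/d)\log N$, and the conclusion holds for almost all instances.
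\end{remark}

The matching upper bound is the lazy algorithm of~\cite{KZ14}. An SoS version appears in~\cite{dKNS20}, and we include the short argument for completeness.

\begin{proposition}[See~\cite{KZ14,dKNS20}]\label{prop:upper}
If $s\le c\delta^2M/\log N$, then with probability $1-o(1)$ both RIP inequalities for $A\sim\QQ$ have SoS certificates of degree $O(1+s^2\log N/(\delta^2M))$.
\end{proposition}

\begin{proof}
Let $\Gamma=A^\top A-I$, let $\Gamma^\circ$ be its off-diagonal part, and let $\delta_r$ be the largest norm of an $r\times r$ principal submatrix of $\Gamma$. Write $w_S=\prod_{i\in S}w_i$. For $|J|\le r\le s$, the equations \eqref{eq:axioms} give $\sum_{S\supseteq J,\,|S|=r}w_S=\binom{s-|J|}{r-|J|}w_J$, by induction on $r$. Hence, for $2\le r\le s$ and modulo \eqref{eq:axioms},
\[
\delta_1+2\,\frac{s-1}{r-1}\,\delta_r\pm x^\top\Gamma x=\sum_i(\delta_1\pm\Gamma_{ii})x_i^2+\binom{s-2}{r-2}^{-1}\sum_{|S|=r}w_S^2\,x_S^\top(2\delta_rI\pm\Gamma^\circ_{S,S})x_S.
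\]
The right side is a sum of squares of degree $2r+2$. For each $r\le s$ we have $\delta_r\le C\sqrt{r\log N/M}$ with probability at least $1-1/N$ \cite[Theorem~9.2]{FR13}. Take $r=\min\{s,\,2+\lfloor C's^2\log N/(\delta^2M)\rfloor\}$ with $C'$ large. Then the constant term on the left is at most $\delta$.
\end{proof}

\begin{corollary}\label{cor:sharp}
Fix $\epsilon>0$, and allow the constants to depend on $\epsilon$. Suppose that $N\ge M^{1+\epsilon}$ and $s\le c\delta^2M/\log N$. The least SoS degree that certifies $(s,\delta)$-$\RIP$ for $A\sim\QQ$ with probability at least $1/2$ is
\[
\Theta\left(1+\frac{s^2\log N}{\delta^2M}\right).
\]
If also $s\ge C\delta\sqrt{M/\log N}$, then the least size of a semidefinite scheme that does so is
\[
N^{\Theta\left(s^2\log N/(\delta^2M)\right)}.
\]
\end{corollary}

\begin{proof}
Here $\ell\ge\frac{\epsilon}{2(1+\epsilon)}\log N$. Combine Theorem~\ref{thm:main} and Proposition~\ref{prop:upper} with the fact that SoS of degree $2r$ is a scheme of size at most $(2N+1)^r$.
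\end{proof}

\begin{remark}[Relation to sparse PCA]
SoS lower bounds for the largest sparse eigenvalue of gaussian matrices were proved in~\cite{MW15,HKP17,PR22}. These concern the analogue of the upper RIP inequality. They reach degrees that are at most a small power of the dimension, and do not determine the order of the degree. For the positively spiked gaussian model, d'Orsi, Kothari, Novikov, and Steurer~\cite{dKNS20} proved a low-degree bound with a logarithmic gain of the same kind as in Theorem~\ref{thm:ldlr}. The main new point of Theorem~\ref{thm:ldlr} is that the entries need not be gaussian.
\end{remark}

\section{Proof for the Lifting Theorem}\label{sec:lift}

Let $p\ge2$ and $q=p/(p-1)$. For a quadratic form $X$ with negative part $X_-\succeq0$, put $\Phi_p(X)=\tr X_-^p$. The inequalities of H\"older and Young give
\begin{equation}\label{eq:dual}
\frac1p\,\Phi_p(X)=\max_{\rho\succeq0}\Big\{-\tr(\rho X)-\frac1q\tr\rho^q\Big\},
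\end{equation}
with the maximum attained at $\rho=X_-^{p-1}$. We will bound the expectation of $\Phi_p$ for a random form by its value on one deterministic form on a larger space. All probability spaces in this section are finite.

The first lemma is a Schatten norm analogue of the fact that relative entropy dominates squared Hellinger distance. Its role here resembles that of the average encoding theorem in quantum communication~\cite{KNTZ07}.

\begin{lemma}\label{lem:trace}
Let $\rho$ be a random positive semidefinite matrix. Put $\bar\rho=\EE\rho$ and $\Delta=\EE(\rho^{1/2}-\bar\rho^{1/2})^2$. Then
\[
\tr\Big(\bar\rho+\frac{\Delta}{2p}\Big)^q\le\EE\tr\rho^q.
\]
\end{lemma}

\begin{proof}
For $u>0$ we have $u^q\ge u+(q-1)u\log u$ and $u\log u\ge2u-2\sqrt u$. By homogeneity and continuity, for all $a,b\ge0$,
\[
a^q-b^q-qb^{q-1}(a-b)\ge(q-1)\,b^{q-1}(\sqrt a-\sqrt b)^2.
\]
As in the proof of Klein's inequality, apply this to each eigenvalue $a$ of $\rho$ and each eigenvalue $b$ of $\bar\rho$. Multiply by the squared inner product of the corresponding unit eigenvectors, and sum. The linear term has expectation zero, so
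\begin{equation}\label{eq:klein}
\EE\tr\rho^q-\tr\bar\rho^q\ge(q-1)\tr(\bar\rho^{q-1}\Delta).
\end{equation}
Next, $\Delta\preceq2\EE\rho+2\bar\rho=4\bar\rho$, so $\bar\rho+t\Delta\preceq2\bar\rho$ for $0\le t\le1/(2p)$. Since $0<q-1\le1$, the map $X\mapsto X^{q-1}$ is operator monotone. Therefore
\[
\frac{d}{dt}\tr(\bar\rho+t\Delta)^q=q\tr\big((\bar\rho+t\Delta)^{q-1}\Delta\big)\le2q\tr(\bar\rho^{q-1}\Delta).
\]
Integrate over $[0,1/(2p)]$, use $q/p=q-1$, and compare with \eqref{eq:klein}.
\end{proof}

\begin{lemma}\label{lem:one}
Let $X$ and $(F_b)_{b\in\Omega}$ be quadratic forms on a Euclidean space $H$. Define a form on $H\oplus L^2(\Omega;H)$ by
\[
\tilde X(g,h)=X(g)+\EE_bF_b\big(g+\sqrt{2p}\,h(b)\big).
\]
Then $\EE_b\Phi_p(X+F_b)\le\Phi_p(\tilde X)$.
\end{lemma}

\begin{proof}
Let $\rho_b$ attain the maximum in \eqref{eq:dual} for $X+F_b$, and define $\bar\rho$ and $\Delta$ as in Lemma~\ref{lem:trace}. Define $\Xi:H\to H\oplus L^2(\Omega;H)$ by
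\[
\Xi v=\Big(\bar\rho^{1/2}v,\ \ b\mapsto(2p)^{-1/2}(\rho_b^{1/2}-\bar\rho^{1/2})v\Big).
\]
Then $\tilde X(\Xi v)=X(\bar\rho^{1/2}v)+\EE_bF_b(\rho_b^{1/2}v)$. Summing over an orthonormal basis of $H$ gives
\[
\tr(\Xi\Xi^*\tilde X)=\EE_b\tr\big(\rho_b(X+F_b)\big).
\]
Also $\Xi^*\Xi=\bar\rho+\Delta/(2p)$, so Lemma~\ref{lem:trace} gives $\tr(\Xi\Xi^*)^q\le\EE_b\tr\rho_b^q$. Now take $\rho=\Xi\Xi^*$ in \eqref{eq:dual} for $\tilde X$.
\end{proof}

In the next two lemmas, $\Omega$ is any finite probability space, and $k$ and $n$ are arbitrary. The variables $Y_{t,i}$ are independent samples from $\Omega$, and for $i\in[n]^k$ we write $Y_i=(Y_{1,i_1},\dots,Y_{k,i_k})$.

\begin{lemma}\label{lem:tensor}
Let $F_{i,b}$, for $i\in[n]^k$ and $b\in\Omega^k$, be quadratic forms on $H$. For $\kappa>0$, define a form on $\bigoplus_{S\subseteq[k]}L^2([n]^S\times\Omega^S;H)$ by
\[
\sM_\kappa\big((h_S)_S\big)=\EE_{i,b}\,F_{i,b}\Big(\sum_S\kappa^{|S|/2}h_S(i_S,b_S)\Big).
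\]
Then $\EE_Y\,\Phi_p(\EE_iF_{i,Y_i})\le\Phi_p(\sM_{2p/n})$.
\end{lemma}

\begin{proof}
First let $k=1$. Apply Lemma~\ref{lem:one} to $Y_{1,1},\dots,Y_{1,n}$ in turn, each time conditioning on the later variables. After $j$ steps the form is
\[
(g,h_1,\dots,h_j)\longmapsto\frac1n\sum_{i\le j}\EE_bF_{i,b}\big(g+\sqrt{2p}\,h_i(b)\big)+\frac1n\sum_{i>j}F_{i,Y_{1,i}}(g),
\]
with $h_i\in L^2(\Omega;H)$. Indeed, the random term treated at each step depends only on $g$. So the new variable enters only through its $H$-component, and its other components lie in the kernel and can be dropped. After $n$ steps, the isometry $h(i,b)=\sqrt n\,h_i(b)$ identifies the form with $\sM_{2p/n}$.

For general $k$, condition on lists $2,\dots,k$ and apply this case to the first list. The result is a random form of the same type with $k-1$ lists. It acts on $H\oplus L^2([n]\times\Omega;H)$ and is built from
\[
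F'_{i',b'}(g,h)=\EE_{i_1,b_1}F_{(i_1,i'),(b_1,b')}\big(g+\sqrt{2p/n}\,h(i_1,b_1)\big).
\]
The lemma follows by induction.
\end{proof}

The form $\sM_\kappa$ damps functions of high coordinate degree. Thus positivity at low degree is enough to make it nearly positive semidefinite.

\begin{lemma}\label{lem:sample}
Let $p\ge\max\{2,\log(kn|\Omega|)\}$ and $\lambda=50pk/n$. Let $x=(i,\sigma)$ be uniform on the product of $[n]^k$ with a finite set. For each $x$, let $\mu^x:\Omega^k\to\RR$ be $B$-bounded and let $0\preceq P_x\preceq I_R$. Then $\sL=\EE_x\mu^x(Y_i)P_x$ satisfies $\EE\Phi_p(\sL)\le eR\theta^p$, where
\begin{itemize}
\item[(a)] one may always take $\theta=e^\lambda B$;
\item[(b)] if $d\ge1$ and every $\mu^x$ is $(d,\eta)$-positive, one may take $\theta=e^\lambda\big(\eta+2B(e\lambda/d)^{d/2}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:tensor} with $F_{i,b}=\EE_\sigma\mu^x(b)P_x$, and put $\kappa=2p/n$. We first show that $\sM_{e\kappa}\succeq-\theta I$. Fix $h=(h_S)_S$ and $x$, and set
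\[
f^S(b)=(e\kappa)^{|S|/2}P_x^{1/2}h_S(i_S,b_S),\qquad a_S=\|h_S(i_S,\cdot)\|,\qquad a^2=\sum_Sa_S^2.
\]
Then $\sM_{e\kappa}(h)=\EE_x\sum_{S,S'}\EE_b\,\mu^x\langle f^S,f^{S'}\rangle$ and $\EE_xa^2=\|h\|^2$. In each term we may replace $\mu^x$ by its marginal on $S\cup S'$, so
\[
\big|\EE_b\,\mu^x\langle f^S,f^{S'}\rangle\big|\le B(9e\kappa)^{(|S|+|S'|)/2}a_Sa_{S'}.
\]
Since $9e\kappa k\le\lambda$, Cauchy--Schwarz gives, for every $j\ge0$,
\[
\sum_{|S|\ge j}(9e\kappa)^{|S|/2}a_S\le a\Big(\sum_{u\ge j}\frac{\lambda^u}{u!}\Big)^{1/2}\le a\Big(\frac{e^\lambda\lambda^j}{j!}\Big)^{1/2}.
\]
The case $j=0$ proves the claim in case (a). In case (b), the pairs with $|S|,|S'|\le d$ contribute at least $-\eta\|\sum_{|S|\le d}f^S\|^2\ge-\eta e^\lambda a^2$. The other pairs contribute at most $2Be^\lambda(\lambda^d/d!)^{1/2}a^2$ in absolute value. As $d!\ge(d/e)^d$, the claim follows in this case too.

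Rescaling each $h_S$ by $e^{-|S|/2}$, we obtain $\sM_\kappa(h)\ge-\theta\sum_Se^{-|S|}\|h_S\|^2$. The summand indexed by $S$ has dimension at most $R(n|\Omega|)^{|S|}$. By monotonicity of eigenvalues,
\[
\Phi_p(\sM_\kappa)\le R\theta^p\big(1+n|\Omega|e^{-p}\big)^k\le eR\theta^p.\qedhere
\]
\end{proof}

A direct use of Lemma~\ref{lem:sample} would require $p\ge\log|\Omega|$, which is too large for lists of length $n$. We therefore sample in two stages. The first reduces the alphabet to polynomial size.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $m=N^{15}$. Draw i.i.d.\ samples $W_{t,i,j}\sim\gamma$ for $(t,i,j)\in[k]\times[n]\times[m]$, and independent uniform indices $J_{t,i}\in[m]$. We may assume that $Y_{t,i}=W_{t,i,J_{t,i}}$. For $x=(i,\sigma)\in\sX$, define $\mu^x$ on $[m]^k$, equipped with the uniform measure, by
\[
\mu^x(j)=\mu\big((\sigma_tW_{t,i_t,j_t})_{t\in[k]}\big).
\]

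\emph{First stage.} We claim that, with probability at least $1-e^{-N}$, every $\mu^x$ is $6B$-bounded and $(d,BN^{-d})$-positive. Fix $x$. By symmetry of $\gamma$, the $k$ lists $(\sigma_tW_{t,i_t,j})_{j\in[m]}$ consist of i.i.d.\ samples from $\gamma$. We apply Lemma~\ref{lem:sample} to these lists with $p=N^4$. Here $\lambda=50pk/m$ satisfies $e\lambda\le N^{-9}$ and $e^\lambda\le2$.

For $V\subsetneq[k]$ and $b_V\in\Omega^V$, the functions $\pm\mu(b_V,\cdot)$ are $3^{|V|}B$-bounded. Apply part (a) with $R=1$, followed by Markov's inequality. The average of $\mu(b_V,\cdot)$ over the lists outside $V$ exceeds $6\cdot3^{|V|}B$ in absolute value with probability at most $2e\,3^{-p}$. There are at most $(1+|\Omega|)^k\le e^{2N^3}$ pairs $(V,b_V)$, and the bound for $V=[k]$ is automatic. So $\mu^x$ is $6B$-bounded except with probability $2e^{1+2N^3}3^{-p}$.

For positivity, let $\varphi(j)\in\RR^{R'}$ list the values at $j$ of an orthonormal basis of the functions on $[m]^k$ of coordinate degree at most $d$. We have $R'\le(km)^d\le N^{16d}$. This space of functions is invariant under a group that acts transitively on $[m]^k$, so $\|\varphi(j)\|^2=R'$ for every $j$. Apply part (b) to $\mu$ and the matrices $\varphi(j)\varphi(j)^\top/R'$, with degree $4d$ and $\eta=0$. Then $\theta\le4BN^{-18d}$. Except with probability $eR'3^{-p}$,
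\[
\EE_j\,\mu^x(j)\varphi(j)\varphi(j)^\top\succeq-3\theta R'I\succeq-BN^{-d}I.
\]
This is the required positivity. A union bound over the at most $N^N$ choices of $x$ proves the claim.

\emph{Second stage.} Condition on samples $W$ for which the claim holds. Since $\mu(Y_x)=\mu^x(J_{1,i_1},\dots,J_{k,i_k})$, we can apply Lemma~\ref{lem:sample}(b) to the lists $(J_{t,i})$ over the alphabet $[m]$, with $p=16\log N$. Now $\lambda=800k\log N/n=800\alpha d/C_0$, so $\lambda\le d$ if $C_0\ge800$. Also $e\lambda/d\ge N^{-2}$, because $d\le k$ and $n\le N$. Therefore
\[
\theta=e^\lambda B\big(N^{-d}+12(e\lambda/d)^{d/2}\big)\le13B(e^3\lambda/d)^{d/2}\le e^{-1}B\alpha^{d/2}
\]
if $C_0$ is large enough. By Markov's inequality, $\EE_x\mu(Y_x)P_x$ has an eigenvalue below $-eR\theta$ with probability at most $e^{1-p}=eN^{-16}$. Adding the two failure probabilities completes the proof.
\end{proof}

\section{Proofs for the Lower Bounds}\label{sec:lower}

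We return to Definitions~\ref{def:lists} and~\ref{def:planted}. Note that $s/3\le k\le s/2$, $kn\ge N/4$, and $\beta\le C\delta$. Let $\sE$ be the event that all entries of $\sqrt MA$ are at most $N/2$ in absolute value. Then $\QQ(\sE^c)\le e^{-cN^2}$. On $\sE$ no clipping occurs, so
\begin{equation}\label{eq:round}
\|Ax\|^2\le N^3\quad\text{and}\quad\big|\|Ax\|^2-G(Y_x)\big|\le N^2e^{-2N}\qquad\text{for all }x\in\sX.
\end{equation}

Let $z_1,\dots,z_k$ be i.i.d.\ copies of an entry of $Y_{1,1}$. They are symmetric. Clipping and rounding do not increase absolute values, so $\EE e^{tz_1}\le e^{K^2t^2/2}$, and $\EE z_1^2\in[1/2,1]$ for large $N$. Put $\zeta_U=k^{-1/2}\sum_{t\in U}z_t$ and $\zeta=\zeta_{[k]}$. The density $\pi$ is the product, over the $M$ rows, of
\[
\omega(z_1,\dots,z_k)=e^{-\beta\zeta^2}/Z,\qquad\text{where }Z=\EE e^{-\beta\zeta^2}\ge e^{-\beta}.
\]
We write $\Pr_\pi$ for probability under the density $\pi$, and set $\tau=\delta(1-\delta)/6$.

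\begin{lemma}\label{lem:planted}
If $k\ge C$, then $\Pr_\pi[G>1-\delta-2\tau]\le e^{-c\delta^2M}$.
\end{lemma}

\begin{proof}
Let $v(t)=\EE\zeta^2e^{-t\zeta^2}/\EE e^{-t\zeta^2}$. Then $-v'(t)$ is the variance of $\zeta^2$ under the tilted law. For a centered gaussian $\zeta$ this would equal $2v(t)^2$. By the Berry--Esseen theorem and the sub-gaussian tail bound, the quantities $\EE\zeta^ae^{-t\zeta^2}$ for $a\in\{0,2,4\}$ approach their gaussian values as $k\to\infty$. The convergence is uniform over the law of $z_1$ and over $0\le t\le2\delta_0/(1-\delta_0)$. So for $k\ge C$ we have $-v'\ge v^2$, that is $(1/v)'\ge1$, on $[0,\beta]$. Since $v(0)\le1$,
\[
v(\beta)\le\frac1{1+\beta}=\frac{1-\delta}{1+\delta}\le1-\delta-3\tau.
\]
Under $\pi$, the variable $G$ is an average of $M$ i.i.d.\ variables with mean $v(\beta)$. Their subexponential norms are at most $C$, because $\omega\le e^\beta$. Bernstein's inequality gives the result.
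\end{proof}

We next grade functions more finely than by coordinate degree. Split the functions of one entry $z_1$ into three orthogonal spaces: constants, odd functions, and even functions of mean zero. Give these spaces \emph{weights} $0$, $1$, and $2$. For functions of several entries, weights add under tensor products. Write $g^{[j]}$ for the component of $g$ of weight $j$. A polynomial of degree less than $j$ has only weights less than $j$. Negating all the entries multiplies $g^{[j]}$ by $(-1)^j$.

For $g:\Omega^k\to\RR$, let $\bar g(b)=\EE_\sigma g(\sigma_1b_1,\dots,\sigma_kb_k)$. This operation is an orthogonal projection that commutes with taking marginals. We have
\begin{equation}\label{eq:expand}
\EE_xg(Y_x)=\sum_{U\subseteq[k]}n^{-|U|}\sum_{i\in[n]^U}\bar g^{=U}\big((Y_{t,i_t})_{t\in U}\big).
\end{equation}
The terms are orthogonal under $\QQ$, and hence
\begin{equation}\label{eq:parseval}
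\EE_\QQ\big(\EE_xg(Y_x)\big)^2=\sum_{U\subseteq[k]}n^{-|U|}\|\bar g^{=U}\|^2.
\end{equation}

\begin{lemma}\label{lem:local}
There is a constant $C_1$ such that the following holds for every $U\subseteq[k]$ of size $u\ge1$, with $a=C_1\delta u/k$.
\begin{itemize}
\item[(a)] $\EE\pi_U^r\le\exp(Mr^2a^2)$ for $0\le r\le1/a$.
\item[(b)] The function $\bar\pi^{=U}$ has only weights $2j$ with $j\ge u$, and $\|(\bar\pi^{=U})^{[2j]}\|^2\le\binom{M+j-1}{j}a^{2j}$.
\end{itemize}
\end{lemma}

\begin{proof}
The marginal $\pi_U$ is the product over the rows of $\omega_U=\Psi(\zeta_U)/Z$, where
\[
\Psi(y)=\EE\exp\big(-\beta(y+\zeta_{[k]\setminus U})^2\big).
\]
The function $\Psi$ is even. Since $e^{-\beta y^2}$ is the characteristic function of a gaussian of variance $2\beta$, we have $|\Psi^{(2j)}|\le(2\beta)^j(2j-1)!!$. So, for $j\ge1$, $\Psi(y)$ differs from its Taylor polynomial of degree $2j-1$ at zero by at most $\beta^jy^{2j}/j!$.

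Taking $j=1$ and using $Z=\EE\Psi(\zeta_U)$, we get $|\omega_U-1|\le\beta e^\beta(\zeta_U^2+u/k)$. Thus $\omega_U-1$ is centered and has subexponential norm at most $C\delta u/k$. The standard bound on its moment generating function \cite[Proposition~2.7.1]{Ver18} gives
\[
\EE\omega_U^r\le\EE e^{r(\omega_U-1)}\le e^{r^2a^2}\qquad(0\le r\le1/a),
\]
if $C_1$ is large. This proves (a).

For (b), note that $\omega_U$ has only even weights and that $\omega_U^{[0]}=1$. The Taylor polynomial of degree $2j-1$ has no component of weight $2j$. Since $\|\zeta_U^{2j}\|\le(Cju/k)^j$, for $j\ge1$ we obtain
\[
\|\omega_U^{[2j]}\|\le\frac{e^\beta\beta^j}{j!}\Big(\frac{Cju}{k}\Big)^j\le a^j.
\]
There are $\binom{M+j-1}{j}$ ways to split $j$ among $M$ rows, so $\|\pi_U^{[2j]}\|^2\le\binom{M+j-1}{j}a^{2j}$. Finally, $\bar\pi^{=U}$ is the projection of $\pi_U$ onto the tensor products in which every column $b_t$ with $t\in U$ has positive even weight. This proves (b).
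\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldlr}]
Under $\PP$ there is a hidden $x$ for which $Y_x$ has density $\pi$. Since $L\le e^{\beta M}$, we have $\PP(\sE^c)=o(1)$. By \eqref{eq:standing}, $\delta^2M\ge\log N$ and $\tau\ge c/\sqrt N$. The first assertion now follows from Lemma~\ref{lem:planted} and \eqref{eq:round}.

Let $f$ be a polynomial of degree at most $D$ in $A$. Then $\EE_\QQ[f\mid Y]$ is a sum of functions of at most $D$ entries of $Y$, so its weights are at most $2D$. As $L$ is a function of $Y$, it follows that $\|L^{\le D}\|$ is at most the norm of the part of $L$ of weight at most $2D$. The assumption on $D$ and \eqref{eq:standing} give $D\le M$, so $\binom{M+j-1}{j}\le(2eM/j)^j$ for $j\le D$. By \eqref{eq:expand} and Lemma~\ref{lem:local}(b), with $C_2=2eC_1^2$,
\[
\|L^{\le D}\|^2-1\le\sum_{j=1}^D\sum_{u=1}^j\Big(\frac{ek}{nu}\Big)^u\Big(\frac{C_2\delta^2Mu^2}{k^2j}\Big)^j.
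\]
Put $\phi=u/j$, $y=C_2\delta^2Mj/k^2$, $\vartheta=eC_2\delta^2M/(kn)$, and $\Lambda=\log(1/\vartheta)$. With suitable constants in the hypotheses, $\Lambda\ge\frac12\log(N/(\delta^2M))$ and $\max\{1,y\}\le\Lambda^2/12$. The summand equals $\vartheta^u\phi^{-u}y^{j-u}\phi^{2j}$. We have $\phi^{-u}\le2^j$ and
\[
\vartheta^{u/2}\phi^{2j}=\big(e^{-\Lambda\phi/2}\phi^2\big)^j\le(3/\Lambda^2)^j.
\]
So the summand is at most $\vartheta^{u/2}2^{-j}$, and the sum is at most $2\sqrt\vartheta\le C\sqrt{\delta^2M/N}$.
\end{proof}

We now fix the parameters for Theorem~\ref{thm:main}. Let $c_1>0$ be a sufficiently small constant, and set
\[
d=\Big\lfloor\frac{c_1s^2\ell^2}{\delta^2M\log N}\Big\rfloor,\qquad T=8d+2,\qquad B=e^{d\ell/8}.
\]
We prove the theorem with $c=c_1/16$, and with $\ell$ large in terms of $c_1$. Since $R\ge1$ and $\ell\le\log N$, its hypothesis forces $d\ge1$, and then gives
\begin{equation}\label{eq:R}
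R\le N^{-3}e^{d\ell/8}.
\end{equation}
From \eqref{eq:standing}, $T\le10d$, and $k\ge s/3$, we get
\begin{equation}\label{eq:params}
d\le c_1s,\qquad d\log N\le c_1\delta^2M,\qquad\frac{\delta^2MT}{k^2}\le\frac{90c_1\ell^2}{\log N},\qquad\frac{\delta T}{k}\le\frac{30c_1\ell}{\log N}.
\end{equation}
In particular $T\le k\le M$. Also $k\ge1/(3c_1)$, which is large enough for Lemma~\ref{lem:planted}. Since $k/n\le s^2/N$, the parameter $\alpha$ of Theorem~\ref{thm:lift} satisfies
\begin{equation}\label{eq:alpha}
\alpha\le\frac{2C_0\,\delta^2M\log^2N}{c_1\ell^2N}=\frac{2C_0}{c_1\ell^2}\,e^{-\ell}\le e^{-\ell}.
\end{equation}

Let $\sG$ be the set of $b\in\Omega^k$ such that $G(b)\le1-\delta-2\tau$ and $\pi_U(b_U)\le B$ for all $|U|\le T$. Define
\[
\pi'=\pi\mathbf 1_{\sG},\qquad\mu=\sum_{|U|\le T}(\pi')^{=U},\qquad\mu^\sharp=(1-\delta-2\tau-G)\,\mu.
\]

\begin{lemma}\label{lem:tame}
Both $\mu$ and $\mu^\sharp$ are $(4d,0)$-positive. The function $\mu$ is $B$-bounded, and $\mu^\sharp$ is $5N^3B$-bounded.
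\end{lemma}

\begin{proof}
We have $\EE\mu g=\EE\pi'g$ whenever $g$ has coordinate degree at most $T$. If $f$ has coordinate degree at most $4d$, this applies to $g=f^2$ and to $g=(1-\delta-2\tau-G)f^2$. Both are nonnegative on $\sG$, which proves positivity.

For $|U|\le T$ we have $0\le\pi'_U\le\pi_U$, and $\pi'_U$ vanishes wherever $\pi_U>B$. Hence $\pi'_U\le B$ and $|(\pi')^{=U}|\le2^{|U|}B$. Summing over $U\subseteq V$ gives $|\mu_V|\le3^{|V|}B$.

Finally, $G$ is the sum of the $k^2$ terms $G_{t,t'}=\langle b_t,b_{t'}\rangle/(kM)$, each at most $N^2/k$ in absolute value. The marginal of $\mu G_{t,t'}$ on $V$ equals that of $\mu_{V\cup\{t,t'\}}G_{t,t'}$. Thus $|\mu^\sharp_V|\le(1+9kN^2)3^{|V|}B\le5N^3\,3^{|V|}B$.
\end{proof}

\begin{lemma}\label{lem:mass}
$\EE_\QQ\big(\EE_x\mu(Y_x)-1\big)^2\le C/\log^2N$.
\end{lemma}

\begin{proof}
We first show that $\sG$ has almost full probability under $\pi$. Let $r=1+160\log N/\ell$. If $c_1$ is small, the last two bounds in \eqref{eq:params} and Lemma~\ref{lem:local}(a) give $\EE\pi_U^r\le N^d$ for all $|U|\le T$. Therefore
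\[
\Pr\nolimits_\pi[\pi_U>B]\le B^{1-r}\,\EE\pi_U^r\le N^{-19d}.
\]
There are at most $N^{10d}$ such sets $U$. Lemma~\ref{lem:planted} and the second bound in \eqref{eq:params} give $\Pr_\pi[G>1-\delta-2\tau]\le N^{-9d}$. So $\nu=\pi-\pi'$ satisfies $\EE\nu\le2N^{-9d}$. Since $0\le\nu_U\le\pi_U$ and $r\ge3$, for $|U|\le T$ we have
\[
\|\bar\nu^{=U}\|^2\le\EE\nu_U^2\le(\EE\nu_U)^{1/2}(\EE\pi_U^3)^{1/2}\le2N^{-4d}.
\]
Also $\sum_Un^{-|U|}\le e^{k/n}\le e^d$ by \eqref{eq:alpha}. Applying \eqref{eq:parseval} to $\mu-1$, we find
\[
\EE_\QQ\big(\EE_x\mu(Y_x)-1\big)^2\le4e^dN^{-4d}+2\sum_{1\le|U|\le T}n^{-|U|}\|\bar\pi^{=U}\|^2.
\]
Let $1\le|U|=u\le T$ and $a=C_1\delta u/k$. By \eqref{eq:params}, $a^2\le1/2$ and $2Ma^2\le u\ell$. The numbers $\binom{M+j-1}{j}$ count monomials of degree $j$ in $M$ variables, so they are submultiplicative in $j$. Lemma~\ref{lem:local}(b) then yields
\[
\|\bar\pi^{=U}\|^2\le\binom{M+u-1}{u}a^{2u}(1-a^2)^{-M}\le\Big(\frac{2eMa^2}{u}\Big)^ue^{u\ell}.
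\]
Multiplying by $\binom kun^{-u}\le(ek/(nu))^u$ gives at most $(C\delta^2Me^\ell/N)^u=(C/\log^2N)^u$. Summing over $u\ge1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use only the matrices $P_x$ with $x\in\sX$. We begin by rescaling them, in the manner of~\cite{BDP15,LRS15}. If they all vanish, we can take $Q=0$ and no rescaling is needed. Otherwise restrict to the span of their ranges, which does not increase $R$. Let $\bar P$ maximize the determinant over their convex hull. Then $\bar P\succ0$, and first-order optimality gives $\tr(\bar P^{-1}P_x)\le R$ for all $x\in\sX$. Replace $P_x$ by $R^{-1}\bar P^{-1/2}P_x\bar P^{-1/2}$ and each certificate $Q$ by $R\bar P^{1/2}Q\bar P^{1/2}$. This preserves \eqref{eq:cert} on $\sX$, and the new $P_x$ still do not depend on $A$. Now $P_x\preceq I$, and $I/R$ is a convex combination of the $P_x$. So on $\sE$, every certificate satisfies $\tr Q\le RN^3$ by \eqref{eq:round}.

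By Lemma~\ref{lem:tame}, Theorem~\ref{thm:lift} applies to $\mu$ with the family $(P_x)$, and to $\mu^\sharp$ with the scalar family $P_x=1$. By \eqref{eq:alpha}, $B\alpha^{d/2}\le\varepsilon:=e^{-3d\ell/8}$. Together with Lemma~\ref{lem:mass} and Chebyshev's inequality, this shows that with probability at least $1-C/\log^2N$, the event $\sE$ holds and
\[
\EE_x\mu(Y_x)\ge\frac12,\qquad\EE_x\mu(Y_x)P_x\succeq-R\varepsilon I,\qquad\EE_x\mu^\sharp(Y_x)\ge-5N^3\varepsilon.
\]
Suppose that such a matrix $A$ has a certificate $Q$. Multiply \eqref{eq:cert} by $\mu(Y_x)$ and average over $x\in\sX$. The right side becomes
\[
\tr\big(Q\,\EE_x\mu(Y_x)P_x\big)\ge-R^2N^3\varepsilon.
\]
For the left side, note that $\|\mu\|_\infty\le3^kB\le e^N$. By \eqref{eq:round} and the definition of $\mu^\sharp$,
\[
\EE_x\,\mu(Y_x)\big(\|Ax\|^2-(1-\delta)\big)\le-\EE_x\mu^\sharp(Y_x)-2\tau\,\EE_x\mu(Y_x)+N^2e^{-N}\le5N^3\varepsilon-\tau+N^2e^{-N}.
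\]
Comparing the two sides and using \eqref{eq:R}, we obtain
\[
\tau\le6R^2N^3\varepsilon+N^2e^{-N}\le6N^{-3}+N^2e^{-N}.
\]
But \eqref{eq:standing} gives $\tau\ge(1-\delta_0)/(6\sqrt N)$, which is a contradiction for large $N$.
\end{proof}

\end{document}
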